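\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\makeatletter \@addtoreset{equation}{section} \makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}

\begin{document}

\title{$\beta$ matrix models without genericity: bulk universality and its rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $\beta$ matrix models for every $\beta>0$, with locally H\"older potentials and no assumption on the global shape of the equilibrium measure. Let the equilibrium density be positive and $\alpha$-H\"older near one point, and put $\gamma=\min\{1,2/\beta\}$. We prove that the unfolded eigenvalues in a window of length $L$ at this point are within $O(n^\varepsilon(L/n^\alpha)^\gamma)$ of the $\Sine$ process in total variation, and that the correlation functions converge locally uniformly at the rate $n^{-\alpha\gamma+\varepsilon}$. For all locally H\"older confining potentials we also prove rigidity and a bound, uniform in $n$, for the variance of linear eigenvalue statistics.
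\end{abstract}

\section{Introduction and main results}\label{s:1}

For $\beta>0$, the $\beta$ matrix model with potential $V$ is the distribution with density
\begin{equation}\label{p}
p_{n,\beta}(\lambda_1,\dots,\lambda_n)=Q_{n,\beta}^{-1}\prod_{i=1}^ne^{-n\beta V(\lambda_i)/2}\prod_{i<j}|\lambda_i-\lambda_j|^\beta .
\end{equation}
The values $\beta=1,2,4$ give the orthogonal, unitary and symplectic models. We write $p^{(n)}_{k,\beta}$ for the marginal densities of (\ref{p}) and $\mathcal N_n[\varphi]=\sum_i\varphi(\lambda_i)$ for linear eigenvalue statistics. Our only global assumption is the following.

\medskip\noindent\textbf{Condition C1.} \textit{$V$ is locally H\"older continuous, and $V(\lambda)\ge2(1+\epsilon)\log(1+|\lambda|)-C$ for some $\epsilon>0$.}

\medskip
Under C1 the equilibrium measure $\mu$ has a compact support $\sigma$, its potential is continuous, and after adding a constant to $V$ we have (see \cite[Ch.~I]{ST})
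\begin{equation}\label{EL}
U_\mu(z):=\int\log|z-t|\,\mu(dt),\qquad 2U_\mu\le V\ \hbox{on }\mathbb R,\qquad 2U_\mu=V\ \hbox{on }\sigma .
\end{equation}

For $\beta=2$, bulk universality at a point needs only local regularity near that point \cite{PS,LL}. For $\beta=1,4$ and several intervals in $\sigma$ it was proved by Shcherbina \cite{S11}, with the error $O(n^{-1/2})$ and together with a bound on the variance of $\mathcal N_n[\varphi]$. There $V$ is a polynomial and is \emph{generic}: the density of $\mu$ is positive inside $\sigma$, it vanishes as a square root at all edges, and the inequality in (\ref{EL}) is strict off $\sigma$.

These results were later extended to all $\beta$. Fluctuations and partition functions of generic multi-cut models were found in \cite{S13,BG}. Bulk universality was proved for regular one-cut potentials in \cite{BEY,BEY2,BFG}, and for generic multi-cut potentials in \cite{S14,Be}. Some of these papers give error bounds for smooth observables, by comparison with the Gaussian model. The limit is the $\Sine$ process of Valk\'o and Vir\'ag \cite{VV}. More recently, Bourgade and Huang \cite{BH} characterized $\Sine$ by loop equations for rational $\beta$, with an application to regular one-cut models. Assiotis \cite{As} and Chabredier and Lebl\'e \cite{CL} proved uniqueness theorems for the DLR equations of \cite{DHLM}. The latter work yields convergence at a fixed energy, without a rate, for the potentials covered by the local laws of \cite{Pe}.

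To our knowledge, all the existing universality results for $\beta\ne2$ restrict the behavior of $\mu$ on the whole of $\sigma$, and for general $\beta$ none gives a rate in total variation or a pointwise rate for correlation functions. Here we remove the global restriction and obtain both rates. The first theorem concerns the global regime.

\begin{theorem}\label{t:1}
Let $\beta>0$ and let $V$ satisfy C1. There are $C,c>0$ such that for all large $n$:

\noindent(i) for any $B\ge C\log n$, with probability at least $1-e^{-B}-e^{-cn}$,
\[
\sup_{E\in\mathbb R}\big|\#\{i:\lambda_i\le E\}-n\mu((-\infty,E])\big|\le CB^2;
\]
(ii) $\mathbf{Var}\,\mathcal N_n[\varphi]\le C\|\varphi'\|_\infty^2$ for any Lipschitz $\varphi$.
\end{theorem}

For the local regime we fix a point $\lambda_0$.

\medskip\noindent\textbf{Condition C2.} \textit{In a neighborhood of $\lambda_0$ the measure $\mu$ has a positive density $\rho$, which is H\"older continuous with exponent $\alpha\in(0,1]$.}

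\begin{remark}
If $V$ is real analytic, then C2 holds with $\alpha=1$ at every point where $\rho>0$ \cite{DKM}. In particular, every confining polynomial is allowed, whatever critical points it has elsewhere.
\end{remark}

Set
\[
\gamma=\min\{1,2/\beta\},\qquad \xi(\lambda)=n\int_{\lambda_0}^\lambda d\mu .
\]
An \emph{$L$-observable} is a measurable function $\Phi$ of a locally finite set of points such that $|\Phi|\le1$ and $\Phi$ depends only on the points in $[-L,L]$. We normalize $\Sine$ to have intensity one. Our main result is the following bound in total variation.

\begin{theorem}\label{t:2}
Let $\beta>0$ and let C1--C2 hold. For every $\varepsilon>0$ there is $C$ such that for all $n$, all $L\ge1$ and all $L$-observables $\Phi$,
\begin{equation}\label{main}
\big|\E\,\Phi(\{\xi(\lambda_i)\}_{i=1}^n)-\E\,\Phi(\Sine)\big|\le Cn^\varepsilon\big(L/n^\alpha\big)^\gamma .
\end{equation}
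\end{theorem}

Thus for $\alpha=1$ a block of $n^{1-\delta}$ consecutive unfolded eigenvalues can be coupled to coincide with $\Sine$, with probability tending to one. To state the pointwise version, put $q_n=n\rho(\lambda_0)$ and
\[
\mathcal R^{(n)}_k(s_1,\dots,s_k)=\frac{n!}{(n-k)!\,q_n^k}\,p^{(n)}_{k,\beta}(\lambda_0+s_1/q_n,\dots,\lambda_0+s_k/q_n).
\]

\begin{theorem}\label{t:3}
Let $\beta>0$, let C1--C2 hold, and let $\mathcal R_k$ be the $k$-point correlation function of $\Sine$. For every $k$ and $\varepsilon>0$, uniformly on compact subsets of $\mathbb R^k$,
\[
\mathcal R_k^{(n)}=\mathcal R_k+O(n^{-\alpha\gamma+\varepsilon}).
\]
\end{theorem}

\begin{remark}
The density of the Gaussian model has a correction of order $n^{-1}$ for $\beta=1$ \cite{FFG}, and of order $n^{-2/\beta}$ for even $\beta$ \cite{DF}. So for these $\beta$ and $\alpha=1$ the exponent in Theorem \ref{t:3} cannot be improved. We prove no lower bound in the other cases. For the potentials of \cite{S11}, Theorem \ref{t:3} replaces $n^{-1/2}$ by $n^{-1+\varepsilon}$ when $\beta=1$. When $\beta=4$ it recovers the rate $n^{-1/2}$ only up to $n^\varepsilon$. We do not extend to non-generic $V$ the $O(1)$ estimates of \cite{S11} for $\log Q_{n,\beta}$ and $\E\,\mathcal N_n[\varphi]$.
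\end{remark}

The proof shows that a log-gas in a window forgets the frozen particles outside it at the rate $\gamma$. Monotonicity and explicit barriers reduce the effect of these particles to a translation. This translation matters only modulo one, and it is smoothed out by the fluctuations at intermediate scales. Each use of these facts improves the exponent of decay, and the exponents converge to $\gamma$.

Several ingredients come from earlier work. Conditioning on the exterior particles is the starting point of \cite{BEY,DHLM}, and changes of variables were used in \cite{S14,BFG}. Discrepancy bounds through Lagrange polynomials go back to Blatt \cite{Bl}; see \cite{AR} for planar Coulomb gases. Exponential tilting turns bounds on means into bounds on variances in \cite{Jo}. Monotone comparison is a standard tool for random tilings (see \cite{Ag}), and monotonicity was used for Riesz gases in \cite{Bou}. Slowly varying translations come from \cite{FP} and were applied to the log-gas in \cite{AS,CL}. Making the translation complex is the idea of McBryan and Spencer \cite{MS}.

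Theorem \ref{t:1} is proved in Section \ref{s:2}. Theorems \ref{t:2} and \ref{t:3} are proved in Section \ref{s:3}, assuming three lemmas whose proofs occupy Section \ref{s:4}.

\section{Proof of Theorem \ref{t:1}}\label{s:2}

\begin{lemma}\label{l:1}
Let $\Theta\ge1$, let $J$ be an interval with $|J|\ge1/\Theta$, and let $q=|p|^\beta e^f$, where $p$ is a real polynomial of degree at most $\Theta$. If $x\in J$ and $f\ge f(x)-C_0$ on $J$, then $q\ge2^{-\beta}e^{-C_0}q(x)$ on a subinterval of $J$ of length $(4\Theta^3)^{-1}$.
\end{lemma}

\textit{Proof.} By Markov's inequality, $|p'|\le2\Theta^2|J|^{-1}\max_J|p|$ on $J$. Hence $|p|\ge\frac12\max_J|p|$ within the distance $|J|/4\Theta^2$ of a maximum point. $\square$

\medskip
In particular, if $q$ is a probability density, then $q(x)\le C\Theta^3$.

\begin{lemma}\label{l:2}
Let $n\ge2$ points in an interval $I$, $|I|\le n^{C_0}$, have a density proportional to $\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{-\beta W(x_i)}$. Let $m$ be a measure of mass $n$ with compact support in $I$ and continuous potential $U(z)=\int\log|z-t|\,m(dt)$. Put $s=n^{-C_0}$ and assume that

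\noindent(a) each $x\in I$ lies in an interval $J\subset I$ of length $s$ on which $W\le W(x)+C_0$;

\noindent(b) $U\ge W-C_0$ on $\mathrm{supp}\,m$, and $U(z)\le W(x)+C_0$ for $x\in I$, $z\in\mathbb C$, $|z-x|\le s$.

\noindent Then there is $C=C(\beta,C_0)$ such that for $B\ge C\log n$, with probability at least $1-e^{-B}$,
\[
\sup_E\big|\#\{i:x_i\le E\}-m((-\infty,E])\big|\le CB^2 .
\]
\end{lemma}

\textit{Proof.} Let $\omega(z)=\prod_j(z-x_j)$. The conditional density $q_i(x)$ of $x_i$ given the other points is proportional to $|\omega(x)/(x-x_i)|^\beta e^{-\beta W(x)}$. By (a) and Lemma \ref{l:1}, $q_i\le n^C$. Hence, with probability at least $1-n^Ce^{-2B}\ge1-e^{-B}$,
\begin{equation}\label{sep}
q_i(x_i)\ge e^{-2B},\qquad|x_i-x_j|\ge e^{-2B}\qquad\hbox{for all }i\ne j .
\end{equation}
We work on this event. Set $u=\log|\omega|-U$ and $u^*=\max_{\mathrm{supp}\,m}u$. The bound $q_i(x)/q_i(x_i)\le n^Ce^{2B}$ and (b) give
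\begin{equation}\label{fek}
u^*\le\log|\omega'(x_i)|-W(x_i)+CB\qquad\hbox{for all }i.
\end{equation}

The function $u$ is subharmonic outside $\mathrm{supp}\,m$, including at infinity, where it vanishes. So $u\le u^*$ everywhere, and $u^*\ge0$. Put $\delta=e^{-3B}$. On the circle $|z-x_i|=\delta$ we have $|\omega(z)|\ge\delta|\omega'(x_i)|/2$ by (\ref{sep}). Together with (b) and (\ref{fek}), this gives $u\ge u^*-CB$ on all these circles. Outside the corresponding discs $u$ is superharmonic, including at infinity, so the same lower bound holds there. Evaluating at infinity we get $u^*\le CB$. Therefore $|u|\le CB$ for $\Im z\ge\delta$.

Let $\Delta=\sum_i\delta_{x_i}-m$. Since $u$ is harmonic in the upper half-plane and $\Delta$ has zero total mass,
\[
|\partial_Eu(E+iy)|=\Big|\int\frac{(E-t)\,\Delta(dt)}{(E-t)^2+y^2}\Big|\le\min\Big\{\frac{CB}y,\frac{n|I|}{y^2}\Big\},\qquad y\ge2\delta .
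\]
Integration over $y\ge2\delta$ yields $|\int\arctan\frac{E-t}{2\delta}\,\Delta(dt)|\le CB^2$.

It remains to replace the arctangent by $\frac\pi2\,\mathrm{sgn}(E-t)$. The error in the integrand is at most $C\min\{1,\delta/|E-t|\}$. Its sum over the points is $O(1)$ by (\ref{sep}). For $x\in\mathrm{supp}\,m$, assumption (b) gives
\[
\tfrac12\log2\cdot m([x-s,x+s])\le U(x+is)-U(x)\le2C_0 .
\]
So the integral of the error with respect to $m$ is at most $C(1+n\delta/s)\le C$. $\square$

\medskip\noindent
\textit{Proof of Theorem \ref{t:1}.} (i) We first confine the eigenvalues. By Lemma \ref{l:1}, the conditional density $q_i$ of $\lambda_i$ is at most $n^C$ on $\sigma$. For a polynomial $p$ of degree $n-1$, the maximum of $|p|e^{-(n-1)U_\mu}$ over $\mathbb C$ is attained on $\sigma$. So (\ref{EL}) and C1 give, for a large constant $A$,
\begin{equation}\label{conf}
q_i(x)\le n^Ce^{\beta((n-1)U_\mu(x)-nV(x)/2)}\le n^C(1+|x|)^{-cn},\qquad|x|\ge A .
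\end{equation}
Hence all eigenvalues lie in $I=[-A,A]$ with probability $1-e^{-cn}$, and we condition on this event.

We apply Lemma \ref{l:2} with $W=nV/2$ and $m=n\mu$. Let $\kappa<1$ be a H\"older exponent of $V$ on $[-A-2,A+2]$. Since $U_\mu(x+iy)$ is the Poisson integral of $U_\mu$, (\ref{EL}) gives $U_\mu(x+iy)\le V(x)/2+C|y|^\kappa$ for $|x|\le A+1$, $|y|\le1$. Thus (a) and (b) hold for large $C_0$, and (i) follows.

\medskip
(ii) We use the Holley criterion in the form of \cite[Theorem 2.2]{KR}, combined with \cite{Str}. If two probability densities with respect to a product measure on $\mathbb R^n$ satisfy
\begin{equation}\label{Hol}
p(x\wedge x')\,p'(x\vee x')\ge p(x)\,p'(x'),
\end{equation}
then $p\preceq p'$. This means that there is a coupling in which $X_i\le X_i'$ for all $i$.

The function $(b-a)_+^\beta$ is a log-concave function of $b-a$, so it satisfies (\ref{Hol}) with $p=p'$. The same is then true of $\prod_{i<j}(x_j-x_i)_+^\beta$, multiplied by arbitrary weights of the separate coordinates. For ordered points this has two consequences.

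\smallskip\noindent
(M1) Multiplying the density by an increasing function increases the law.

\noindent
(M2) The conditional law of some coordinates increases with the values of the others.

\smallskip
By (\ref{conf}), it suffices to bound the variance for the model conditioned on $[-A,A]$. Rescale this interval to $[-1,1]$, and let $w$ be the one-particle weight. Denote by $\mathbf P^f$ the law of the ordered points with the weight $we^f$, and put $e(t)=\E^{tx}\sum_ix_i$.

Consider $n+1$ ordered points with the interaction $\prod(z_j-z_i)_+^\beta$ and the one-particle measure $we^{tx}(2-x)^{-\beta}dx+\delta_{-2}+\delta_2$. Restrict this measure to the vectors $(x_1,\dots,x_n,2)$, or to the vectors $(-2,x_1',\dots,x_n')$, where all $x_i,x_i'\in[-1,1]$. Then
\[
x\sim\mathbf P^{tx},\qquad x'\sim\mathbf P^{tx+g},\qquad g(x)=\beta\log\frac{2+x}{2-x}.
\]
The minimum of two such vectors is of the second type, and the maximum is of the first type. So (\ref{Hol}) gives $(-2,x')\preceq(x,2)$, and thus $\E\sum x_i'\le e(t)+4$. Since $g'\ge\beta$, (M1) yields
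\[
e(t+\beta)\le e(t)+4 .
\]

Let $|\varphi'|\le1$ and $|t|\le\beta/2$. By (M1), both $\mathbf P^{t\varphi}$ and $\mathbf P^0$ lie between $\mathbf P^{-\beta x/2}$ and $\mathbf P^{\beta x/2}$. Writing $\varphi$ as a difference of two nondecreasing $1$-Lipschitz functions, we get
\[
|\E^{t\varphi}\mathcal N_n[\varphi]-\E^0\mathcal N_n[\varphi]|\le2\big(e(\beta/2)-e(-\beta/2)\big)\le8 .
\]
Integration in $t$ gives $\E^0\exp\{\pm\frac\beta2(\mathcal N_n[\varphi]-\E^0\mathcal N_n[\varphi])\}\le e^{4\beta}$, which bounds the variance. $\square$

\section{Conditional distributions and bulk universality}\label{s:3}

In this section and the next one $N$ is a large parameter. We write $a\lesssim b$ if $|a|\le C(\log N)^Cb$. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

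An increasing sequence $y=(y_j)_{j\in\mathbb Z}$ is \emph{$M$-regular} if $\sup_j|y_j-j|\le M$. We always assume $1\le M\le(\log N)^{C_0}$, and say \emph{regular} when the value of $M$ is unimportant. All statements are made for every fixed $C_0$, and the constants may depend on it.

For regular $y$ and $1\le K\le N$, let $\nu_K^y$ be the law of the following random sequence $x$. The points $x_j=y_j$, $|j|\ge K$, are frozen. The remaining points satisfy $y_{-K}<x_{-K+1}<\dots<x_{K-1}<y_K$ and have a density proportional to
\begin{equation}\label{nu}
\prod_{-K<i<k<K}(x_k-x_i)^\beta\prod_{|i|<K}w(x_i)^\beta,\qquad
w(x)=\lim_{R\to\infty}\prod_{K\le|j|\le R}\Big|\frac{x-y_j}{x_*-y_j}\Big| .
\end{equation}
Here $x_*$ is any point of $(y_{-K},y_K)$. We write $\nu_K$ when $y_j=j$, and $\nu_K^{\mathbb Z+s}$ when $y_j=j+s$.

These laws commute with translations and with shifts of the index. They are also consistent: under $\nu_K^y$, the conditional law given $(x_j)_{|j|\ge r}$ is $\nu_r^x$ for $r\le K$. By (M2), which passes to the limit in (\ref{nu}), $\nu_K^y$ increases with $y$. We claim that for $M$-regular $y$
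\begin{equation}\label{rig}
x\sim\nu_K^y\quad\hbox{is $(M+\log^5N)$-regular w.o.p.}
\end{equation}
Since $\nu_K^{\mathbb Z-M}\preceq\nu_K^y\preceq\nu_K^{\mathbb Z+M}$, it suffices to consider $\nu_K$ with $K\ge2$. In this case $w=e^{-W}$ up to a constant factor, where $W(x)=\log\Gamma(K+x)+\log\Gamma(K-x)$. Let $m$ be the Lebesgue measure on $[-K+\frac12,K-\frac12]$. Its potential is
\[
U(x)=\sum_\pm\big(a_\pm\log|a_\pm|-a_\pm\big),\qquad a_\pm=K-\tfrac12\pm x .
\]
Stirling's formula gives assumption (b) of Lemma \ref{l:2}. Assumption (a) holds because $W$ is even and convex, and is bounded in derivative by $C$ near $0$. Lemma \ref{l:2} with $B=\log^2N$ now proves (\ref{rig}).

Definition (\ref{nu}), monotonicity and (\ref{rig}) do not require the frozen points to be ordered among themselves. It is enough that $y_j\ge y_K$ for $j\ge K$ and $y_j\le y_{-K}$ for $j\le-K$.

For an $L$-observable $\Phi$ put $\bar\Phi=\Phi-\nu_N\Phi$. Consider the statement
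\begin{equation}\tag{$H_\theta$}
\nu_K^y\bar\Phi\lesssim(L/K)^\theta\quad\hbox{uniformly in $K\le N$, $L\ge1$, $\Phi$ and regular $y$.}
\end{equation}

\begin{proposition}\label{p:1}
$(H_\theta)$ holds for every $0\le\theta<\gamma$.
\end{proposition}

The proof uses four lemmas, in which $0\le\theta<1$. The first shows that $(H_\theta)$ survives slowly varying changes of the density.

\begin{lemma}\label{l:3}
Assume $(H_\theta)$. Let $y$ be $M$-regular and $M'=M+\log^5N$. Let $\Psi$ be a complex function on the support of $\nu_K^y$ that vanishes on sequences which are not $M'$-regular. Assume that $|\Psi|\le C$, and that $|\Psi(x)-\Psi(x')|\le Cr/K$ whenever $x,x'$ are $M'$-regular and agree for $|j|\ge r$. Then $\nu_K^y(\bar\Phi\Psi)\lesssim(L/K)^\theta$.
\end{lemma}

\textit{Proof.} Let $x^{(r)}$ be obtained from $x$ by spacing the points with $|i|<r$ equally between $x_{-r}$ and $x_r$. If $x$ is $M'$-regular, so is $x^{(r)}$. Put $r_l=\lceil2^{-l}K\rceil$, stopping at $r_{l_0}=1$, and $\Psi_l(x)=\Psi(x^{(r_l)})$. Then $\Psi_0$ is constant, and
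\[
\Psi=\Psi_0+\sum_{l=1}^{l_0}(\Psi_l-\Psi_{l-1})+(\Psi-\Psi_{l_0}).
\]
The $l$-th difference depends only on $(x_j)_{|j|\ge r_l}$, and it is $O(r_l/K)$ on $M'$-regular sequences. In the corresponding term we may replace $\bar\Phi$ by $\nu_{r_l}^x\bar\Phi$. The last difference is $O(1/K)$ on $M'$-regular sequences. By $(H_\theta)$ and (\ref{rig}),
\[
\nu_K^y(\bar\Phi\Psi)\lesssim\sum_{l=0}^{l_0}\frac{r_l}K\Big(\frac L{r_l}\Big)^\theta\lesssim\Big(\frac LK\Big)^\theta.\qquad\square
\]

The other three lemmas are proved in Section \ref{s:4}.

\begin{lemma}\label{l:4}
Assume $(H_\theta)$. If $y,y'$ are $M$-regular and $L+M<r\le N$, then
\[
\nu_r^y\Phi-\nu_r^{y'}\Phi\lesssim\Big(\frac Lr\Big)^\theta\sum_{|j|\ge r}a_j|y_j-y_j'|,\qquad a_j=\sum_{|i|<r}\frac1{(j-i)^2}.
\]
\end{lemma}

\begin{lemma}\label{l:5}
Let $y$ be $M$-regular. There are a number $S$, $|S|\le M$, and a coupling of $X\sim\nu_K^y$ and $Y\sim\nu_K$ such that for all $j$
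\[
\E|X_j-Y_j-S|\lesssim K^{-1/4}+\min\{1,|j|/K\}.
\]
If $y_j=j+s$ for all $|j|>K+2$, then one can take $S=s$.
\end{lemma}

Set $g_K(s)=\nu_K^{\mathbb Z+s}\bar\Phi$ and $t_*=2\log^2N$.

\begin{lemma}\label{l:6}
Assume $(H_\theta)$. Let $r/L$ and $K/r$ exceed a sufficiently high power of $\log N$, and put $\Lambda=\log(K/r)-4$. There is a function $G$, analytic in the square $|\Re z|,|\Im z|\le t_*$, such that $G(t)-g_K(t)$ is negligible for real $t$ and
\[
G(t+i\tau)\lesssim(L/r)^\theta\exp\{\beta\pi^2\tau^2/2\Lambda\}.
\]
\end{lemma}

\noindent\textit{Proof of Proposition \ref{p:1}.} Statement $(H_0)$ is trivial. It suffices to show that $(H_\theta)$ implies $(H_{(3\theta+\gamma)/4})$, since the iterates of this map increase to $\gamma$.

We may assume that $K/L$ exceeds any prescribed power of $\log N$, as otherwise there is nothing to prove. Put
\[
r=\lceil K(L/K)^{1/4}\rceil,\qquad\eta=(L/r)^\theta(r/K)^\gamma\le C(L/K)^{(3\theta+\gamma)/4}.
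\]

\textit{Reduction to a translation.} Let $y$ be regular, and take $X,Y,S$ from Lemma \ref{l:5}. By consistency,
\[
\nu_K^y\bar\Phi-g_K(S)=\E\big(\nu_r^X\Phi-\nu_r^{Y+S}\Phi\big).
\]
We have $\sum a_j\lesssim1$, and $a_j\le Cr/j^2$ for $|j|>2r$. Hence (\ref{rig}) and Lemmas \ref{l:4} and \ref{l:5} give
\begin{equation}\label{red}
\nu_K^y\bar\Phi-g_K(S)\lesssim(L/r)^\theta(K^{-1/4}+r/K)\lesssim\eta .
\end{equation}
The same holds with $K-1$ in place of $K$.

\textit{Periodicity.} Let $s\lesssim1$. Take $x\sim\nu_K^{\mathbb Z+s}$, or take $x\sim\nu_K^{\mathbb Z+s+1}$ and increase all its indices by one. In both cases $x_j=j+s$ for $|j|>K$, and the conditional law given $(x_j)_{|j|\ge K-1}$ is $\nu_{K-1}^x$. By (\ref{red}) and the last assertion of Lemma \ref{l:5}, both $g_K(s)-g_{K-1}(s)$ and $g_K(s+1)-g_{K-1}(s)$ are $\lesssim\eta$. Thus
\begin{equation}\label{per}
g_K(s+1)-g_K(s)\lesssim\eta .
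\end{equation}

\textit{Smoothing.} Let
\[
\varpi(z)=(\sqrt\pi\log N)^{-1}e^{-z^2/\log^2N},\qquad m_0=\lceil\log^2N\rceil .
\]
By Poisson summation, $\sum_{|m|\le m_0}\varpi(s+m)-1$ is negligible for $|s|\le1/2$. So (\ref{per}) and Lemma \ref{l:6} give
\[
g_K(s)-\Sigma(s)\lesssim\eta,\qquad\Sigma(s):=\sum_{|m|\le m_0}\varpi(s+m)G(s+m).
\]
Take $s_0,s\in[-\frac12,\frac12]$ with $s_0\le s\le s_0+\frac12$. The residue theorem gives
\[
\Sigma(s)-\Sigma(s_0)=\frac1{2i}\oint\varpi(z)G(z)\big(\cot\pi(z-s)-\cot\pi(z-s_0)\big)dz ,
\]
where the contour bounds the rectangle
\[
-m_0-\tfrac14\le\Re z-s_0\le m_0+\tfrac34,\qquad|\Im z|\le\tau:=2\Lambda/\beta\pi .
\]
On the vertical sides $\varpi$ is negligible, $|G|\le N^C$, and the cotangents are bounded. On the horizontal sides $|\varpi|\le C$ and $G\lesssim(L/r)^\theta e^{2\Lambda/\beta}$, while the difference of the cotangents is $O(e^{-2\pi\tau})=O(e^{-4\Lambda/\beta})$. Therefore
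\[
\Sigma(s)-\Sigma(s_0)\lesssim(L/r)^\theta(r/K)^{2/\beta}\le\eta .
\]

Combining this with (\ref{per}) and (\ref{red}), we get $\nu_K^y\bar\Phi-g_K(0)\lesssim\eta$ for all regular $y$. The average of $\nu_K^y\bar\Phi$ over $y\sim\nu_N$ is $\nu_N\bar\Phi=0$. By (\ref{rig}) it follows that $g_K(0)\lesssim\eta$, and so $\nu_K^y\bar\Phi\lesssim\eta$. $\square$

\medskip\noindent
\textit{Proof of Theorem \ref{t:2}.} Take $N=n$ and $M=\log^5n$. By Theorem \ref{t:1}(i) with $B=\log^2n$, we can shift the indices of the ordered eigenvalues by a constant so that $x_j=\xi(\lambda_j)$ satisfy
\begin{equation}\label{rig2}
|x_j-j|\le M\quad\hbox{for all $j$, w.o.p.}
\end{equation}
By C2, the inverse map $Z=\xi^{-1}$ is defined on $[-2n_0,2n_0]$, where $n_0=\lfloor cn\rfloor$, and
\begin{equation}\label{Z}
|\log Z'(a)-\log Z'(b)|\le Cn^{-\alpha}|a-b|^\alpha .
\end{equation}

Suppose that the counting function of the eigenvalues differs from that of $n\mu$ by $\lesssim1$. Move one unfolded point from $a$ to $a'$, where $|a-a'|\lesssim1$. By (\ref{EL}), the logarithm of the density in the unfolded variables changes by
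\[
\mathcal D=\log\frac{Z'(a')}{Z'(a)}+\beta\int\log\Big|\frac{Z(a')-\lambda}{Z(a)-\lambda}\Big|\Big(\sum_l\delta_{\lambda_l}-n\mu\Big)(d\lambda),
\]
where the sum runs over the other points. We claim that for $2(|a|+|a'|+1)\le r\le n_0$
\begin{equation}\label{move}
\mathcal D-\beta\int_{-r}^r\log\Big|\frac{a'-t}{a-t}\Big|\Big(\sum_l\delta_{x_l}(dt)-dt\Big)\lesssim n^{-\alpha}+r^{-1}.
\end{equation}

Indeed, on an interval, the integral of a function against the signed measure above is $\lesssim$ its supremum plus its total variation. So the part of $\mathcal D$ with $\lambda\notin Z([-n_0,n_0])$ is $\lesssim1/n$. Similarly, replacing $r$ by $n_0$ in the integral in (\ref{move}) costs $\lesssim1/r$. On $[-n_0,n_0]$ the two integrands differ by $k(a',t)-k(a,t)$, where
\[
k(a,t)=\log\frac{Z(a)-Z(t)}{a-t}.
\]
By (\ref{Z}), the quantities $k(a,t)-\log Z'(a)$, $(a-t)\partial_ak$ and $(a-t)^2\partial_a\partial_tk$ are all $O(n^{-\alpha}|a-t|^\alpha)$. Hence $k(a',t)-k(a,t)\lesssim n^{-\alpha}$ everywhere, and its total variation on $|t-a|\ge2|a-a'|+1$ is $\lesssim n^{-\alpha}$. The remaining interval has length $\lesssim1$ and contains $\lesssim1$ points. The term $\log(Z'(a')/Z'(a))$ is also $\lesssim n^{-\alpha}$, and (\ref{move}) follows.

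Now let $K=\lfloor n^\alpha/\log^{C_1}n\rfloor$ with a large $C_1$. We may assume $L\le K$. Condition on the eigenvalues with $|j|\ge K$, and suppose that they satisfy (\ref{rig2}). Let $y$ be the $M$-regular sequence made of the frozen $x_j$ with $|j|\le n_0$ and of the integers $|j|>n_0$, put in increasing order. The values $y_j$ with $|j|<K$ are immaterial.

The principal value of $\int_{\mathbb R}\log|(a'-t)/(a-t)|\,dt$ is zero. So (\ref{move}) with $r=n_0$ also holds for the change of the logarithm of (\ref{nu}). Let $e^H$ be the density of the conditional law of $(x_i)_{|i|<K}$ with respect to $\nu_K^y$. Let $x,x'$ be $2M$-regular and agree for $|j|\ge r$. Moving the points one at a time, we get $H(x)-H(x')\lesssim rn^{-\alpha}$, and thus $|H(x)-H(x')|\le r/K$ if $C_1$ is large.

Consequently, Lemma \ref{l:3} applies to $\Psi=e^{H(x)-H(x^{(K)})}$ restricted to $2M$-regular sequences, and $\nu_K^y\Psi\ge c$. The conditional expectation of $\bar\Phi$ on the set of these sequences is $\nu_K^y(\bar\Phi\Psi)/\nu_K^y\Psi$. By Proposition \ref{p:1} and (\ref{rig2}), for any $\theta<\gamma$,
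\begin{equation}\label{almost}
\E\,\Phi(\{\xi(\lambda_i)\})-\nu_n\Phi\lesssim(L/n^\alpha)^\theta .
\end{equation}

Proposition \ref{p:1} also gives $\nu_K\Phi-\nu_N\Phi\lesssim(L/N)^\theta$ for $N/2\le K\le N$. Summing over dyadic scales, we see that $\nu_N$ converges in total variation on every bounded window to a point process $\Pi$, and that $\nu_n\Phi-\Pi\Phi\lesssim(L/n)^\theta$. The process $\Pi$ does not depend on $V$. For the Gaussian potential the rescaled eigenvalues converge in law to $\Sine$ \cite{VV}, so (\ref{almost}) shows that $\Pi=\Sine$. Taking $\theta$ close to $\gamma$, we obtain (\ref{main}). $\square$

\medskip\noindent
\textit{Proof of Theorem \ref{t:3}.} Let $A\ge2$ be such that $|s_i|\le A-1$, and put $J=[-A,A]$. With a fixed smooth cutoff, construct a map $\widetilde Z$ equal to $\lambda_0+t/q_n$ for $|t|\le A-1$ and to $Z$ outside $J$. It satisfies (\ref{Z}), and $\widetilde Z^{-1}$ sends $n\mu$ to a measure with density $1+O(n^{-\alpha})\mathbf 1_J$ on $[-n_0,n_0]$. Hence (\ref{move}) holds for $a,a'\in J$ also in the coordinates $\widetilde Z^{-1}(\lambda)$.

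Condition on the number of points in $J$ and on the points outside $J$. These data are the same for $Z$ and $\widetilde Z$. Then $\mathcal R_k^{(n)}(s)=\E F$, where $F$ is the conditional $k$-point correlation function at $s$ in the new coordinates. By Lemma \ref{l:1}, $F\le n^C$.

For $r\ge8A$, define $F_r$ in the same way as $F$, but for points in $J$ with the interaction $\prod|x_i-x_l|^\beta$ and the weight
\[
\exp\Big\{\beta\sum_{x_j\in[-r,r]\setminus J}\log|x-x_j|-\beta\int_{-r}^r\log|x-t|\,dt\Big\}.
\]
Thus $F_r$ is a function of the unfolded points in $[-r,r]$, and this function does not depend on $V$ or $n$.

On the event (\ref{rig2}) there are $\lesssim1$ points in $[-A-1,A+1]$. The rest of the weight has logarithmic derivative $\lesssim1$ on $J$. By Lemma \ref{l:1}, the density of one point given all the others is $\lesssim1$. So is the joint density of $k$ points, and therefore $F_r\lesssim1$. By (\ref{move}) and its proof, on the same event,
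\[
F_{2r}-F_r\lesssim r^{-1},\qquad F-F_r\lesssim n^{-\alpha}+r^{-1}.
\]

Write $F$ as the sum of $F_{8A}$, the differences $F_{2r}-F_r$ over $r=8A\cdot2^l\le n^\alpha/\log n$, and a remainder, which is $\lesssim n^{-\alpha}$ on (\ref{rig2}). Truncate each term other than the remainder at the bound just obtained for it. This changes the expectations negligibly and makes each difference equal to $r^{-1}\log^Cn$ times a $2r$-observable.

Apply Theorem \ref{t:2} to these observables, for our model and for the Gaussian model of size $n'\in[n,2n]$ at the center of its spectrum. Since $\gamma\le1$, the two correlation functions differ by
\[
\lesssim n^{-\alpha}+n^\varepsilon\sum_rr^{-1}(r/n^\alpha)^\gamma\lesssim n^{-\alpha\gamma+\varepsilon}.
\]
If both models are Gaussian, this shows that their correlation functions converge locally uniformly, at the rate $n^{-\gamma+2\varepsilon}$. In particular, all moments of the number of points in a bounded interval stay bounded, so the limits are the correlation functions of $\Sine$. The comparison with $n'=n$ finishes the proof. $\square$

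\section{Bounds for the dependence on the frozen points}\label{s:4}

\textit{Proof of Lemma \ref{l:4}.} We first show that under $\nu_r^y$
\begin{equation}\label{mom}
\E\,(y_r-x_{r-1})^{-1-\beta/2}+\E\,(x_{-r+1}-y_{-r})^{-1-\beta/2}\lesssim1 .
\end{equation}
Forget the order of the free points, and put $J=[y_r-1,y_r]$. Condition on all the points but one, and on the event that this one lies in $J$. Its density is $(y_r-x)^\beta q(x)$ with $q=|p|^\beta e^f$. Here the roots of $p$ are the other points within distance one of $J$, except for $y_r$.

Let $\Theta\ge1$ bound $\deg p$ and $\sup_J|f'|$. We can take $\Theta\lesssim1$ if the sequence is regular, and $\Theta\le N^C$ always. Lemma \ref{l:1} gives
\[
1=\int_J(y_r-x)^\beta q(x)\,dx\ge c\,\Theta^{-3(1+\beta)}\sup_Jq .
\]
So the conditional expectation of $(y_r-x)^{-1-\beta/2}$ is at most $C\Theta^{3(1+\beta)}$. Summing over the points in $J$ and using (\ref{rig}), we bound the first term of (\ref{mom}). The second term is symmetric.

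The segment from $y$ to $y'$ consists of $M$-regular sequences, and none of their frozen points lies in $[-L,L]$. Since $t^{\beta-1}$ is integrable at $0$, we may differentiate (\ref{nu}) along this segment. The derivative of the expectation of $\Phi$ is
\begin{equation}\label{der}
\beta\sum_{|j|\ge r}(y_j'-y_j)\sum_{|i|<r}\mathbf{Cov}\Big(\Phi,\frac1{\hat y_j-x_i}\Big),
\end{equation}
where $\hat y$ is the current point of the segment.

Let $M'=M+\log^5N$, and let $\mathcal B$ be the event that $x$ is not $M'$-regular. Set $F=(\hat y_j-x_i)^{-1}$ if $|j-i|\le4M'$, and $F=(\hat y_j-x_i)^{-1}-(\hat y_j-i)^{-1}$ otherwise. Then $j^2\,\E|F|\mathbf 1_{\mathcal B}$ is negligible. For $|j|\le4r$ this follows from (\ref{mom}) and H\"older's inequality. For $|j|>4r$ it follows from the deterministic bound $|F|\le Cr/j^2$. Moreover, $\E|F|\lesssim(j-i)^{-2}$, by (\ref{mom}) if $|j-i|\le4M'$ and by regularity otherwise.

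For $i\ne0$, the variable $x_i$ is frozen under $\nu_{|i|}^x$. So $(H_\theta)$ gives
\[
\mathbf{Cov}(\Phi,F)=\E\big[(\nu_{|i|}^x\bar\Phi)F\big]-\E\bar\Phi\;\E F\lesssim\Big(\frac L{1+|i|}\Big)^\theta\frac1{(j-i)^2}.
\]
For $i=0$ the same bound is trivial. Since $\theta<1$, the sum of these bounds over $|i|<r$ is at most $C(L/r)^\theta a_j$. Substitution in (\ref{der}) proves the lemma. $\square$

\medskip\noindent
\textit{Proof of Lemma \ref{l:5}.} We use the operator
\[
\mathcal Lf(x)=\mathrm{p.v.}\int\frac{f(x)-f(t)}{(x-t)^2}\,dt=\pi(-\Delta)^{1/2}f(x).
\]
Let $M_1=C_1M+\log^5N$, where $C_1$ is a large absolute constant. Put $\ell=\lceil M_1^3\rceil$, $R_0=K+\ell+\frac12$ and $R=R_0+\ell$. For $|j|>R_0$ and $|t-j|<\frac12$, set $u(t)=y_j-j$.

\textit{The barrier.} Let $\phi=u$ on $|t|>R$, and for $|x|<R$ let
\[
\phi(x)=\frac1\pi\int_{|t|>R}\sqrt{\frac{R^2-x^2}{t^2-R^2}}\;\frac{u(t)\,dt}{|t-x|}.
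\]
This is the Poisson formula of M.~Riesz \cite[Ch.~I]{La}: the kernel has mass one, and $\mathcal L\phi=0$ on $(-R,R)$. Thus $|\phi|\le M$. We put $S=\phi(0)$, which gives the last assertion of the lemma. Define also
\[
b(x)=2M(3\ell)^{1/4}\big((R-x)_+^{-1/4}+(R+x)_+^{-1/4}\big),\qquad\psi=\phi+b,
\]
where $x_+^{-1/4}=0$ for $x\le0$.

The harmonic extension of $x_+^a$ to the upper half-plane is $|z|^a\sin(a(\pi-\arg z))/\sin\pi a$. Hence $\mathcal Lx_+^{-1/4}=\frac\pi4x^{-5/4}$ for $x>0$. Writing $d=R-|x|$ and differentiating the Poisson kernel, we get for $|x|\le R_0$
\begin{equation}\label{bar}
\mathcal L\psi(x)\ge c\,\ell^{1/4}d^{-5/4}\ge c\,\ell d^{-2},\qquad|\psi^{(k)}(x)|\le CMd^{-k},\quad0\le k\le3 .
\end{equation}
Also $\psi\ge M$ for $K\le|x|<R$.

Let $\widetilde\psi=\psi$ on $[-R_0,R_0]$ and $\widetilde\psi=u$ outside. Then $\widetilde\psi\le\psi$, so $\mathcal L\widetilde\psi\ge\mathcal L\psi$ on $(-K,K)$. Put
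\[
T(x)=x+\psi(x),\qquad y_j^+=j+\widetilde\psi(j),\quad|j|\ge K .
\]
The map $T$ is increasing on $[-R_0,R_0]$. We have $y^+\ge y$ and $|y_j^+-j|\le CM$, and no $y_j^+$ lies between $y^+_{-K}=T(-K)$ and $y_K^+=T(K)$. Thus $X\preceq X^+$, where $X^+\sim\nu_K^{y^+}$.

\textit{Comparison.} Let $e^H$ be the density of $(T^{-1}X_i^+)_{|i|<K}$ with respect to $\nu_K$. We show that $H$ decreases in each coordinate on the set of $M_1$-regular sequences. Fix $i$, and write $x=x_i$ and $d=R-|x|\ge2\ell$. With $x_k=k$ for $|k|\ge K$,
\begin{align*}
\partial_iH&=\frac{T''(x)}{T'(x)}+\beta\sum_{k\ne i}\Big(\frac{T'(x)}{T(x)-x_k-\widetilde\psi(x_k)}-\frac1{x-x_k}\Big)
=\frac{T''(x)}{T'(x)}+\beta\sum_{k\ne i}\frac{\kappa(x_k)}{1+\zeta(x_k)},\\
\kappa(t)&=\frac{\psi'(x)(x-t)-\psi(x)+\widetilde\psi(t)}{(x-t)^2},\qquad\zeta(t)=\frac{\psi(x)-\widetilde\psi(t)}{x-t}.
\end{align*}
The infinite sums are symmetric limits.

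If $|t-x|\le d/2$, then $|t|\le R_0$, and we use Taylor's formula and (\ref{bar}). Otherwise we use $|\widetilde\psi|\le CM$. This gives
\[
|\kappa(t)|\le\frac{CM}{d\max\{d,|x-t|\}},\qquad|\zeta(t)|\le\frac{CM}{\max\{d,|x-t|\}}\le\frac12 .
\]
So dropping $T''/T'$ and $\zeta$, and adding the term $k=i$, changes $\partial_iH$ by $O(M^2d^{-2})$.

Next we replace $\sum_k\kappa(x_k)$ by $\mathrm{p.v.}\int\kappa=-\mathcal L\widetilde\psi(x)$. For $|t-x|\le d/2$ we have $|\kappa'|\le CMd^{-3}$. For the other $t$, away from the jumps of $\widetilde\psi$,
\[
|\kappa'(t)|\le\frac{CM/d+|\widetilde\psi'(t)|}{(x-t)^2}.
\]
Since $\int_{-R_0}^{R_0}|\psi'|\le CM\log N$, the total variation of $\kappa$ on $[-R_0,R_0]$ is at most $CMd^{-2}\log N$. By $M_1$-regularity, this interval contributes an error $O(M_1Md^{-2}\log N)$. Outside it, $x_k=k$ and $\widetilde\psi$ is constant on each interval $(k-\frac12,k+\frac12)$, so the error is $O(Md^{-2})$. By (\ref{bar}) and the choice of $\ell$,
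\[
\partial_iH\le-c\,\ell d^{-2}+CM_1^2d^{-2}\log N<0 .
\]

The $M_1$-regular sequences form a convex set, closed under $\wedge$ and $\vee$. By (\ref{rig}), both $T^{-1}X^+$ and $Y$ belong to it w.o.p. Apply (\ref{Hol}) to their laws conditioned on this set. Together with $X\preceq X^+$, this gives a coupling in which w.o.p.
\[
X_i\le Y_i+\phi(Y_i)+b(Y_i),\qquad|i|<K .
\]
The reflected argument gives another coupling, in which w.o.p. $X_i\ge Y_i+\phi(Y_i)-b(Y_i)$. We use the latter only to bound $\E X_i$ from below. Then in the first coupling, up to a negligible error,
\[
\E\,|X_i-Y_i-\phi(Y_i)-b(Y_i)|\le2\,\E\,b(Y_i).
\]
If $K\ge4M_1$ and $|i|\le K/2$, then w.o.p. $b(Y_i)\lesssim K^{-1/4}$ and $\phi(Y_i)-S\lesssim(1+|i|)/K$. This proves the required bound. In the remaining cases it follows from (\ref{rig}). $\square$

\medskip\noindent
\textit{Proof of Lemma \ref{l:6}.} Choose a smooth nonincreasing function $f$, equal to $1$ on $(-\infty,\log r]$ and to $0$ on $[\log(K/2),\infty)$, with $|f'|\le(\Lambda+1)^{-1}$ and $|f''|\le C$. Put
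\[
\chi(x)=f(\log|x|),\qquad h(a,b)=\frac{\chi(a)-\chi(b)}{a-b}.
\]
With $\langle a\rangle=r+|a|$ we have
\begin{equation}\label{h}
|h(a,b)|+\langle a\rangle|\partial_ah(a,b)|\le\frac C{\langle a\rangle+\langle b\rangle}.
\end{equation}
In logarithmic variables, using $\int(f(v+t)-f(v))^2dv\le t^2\int f'^2$, we get
\begin{equation}\label{en}
\iint h^2\,da\,db\le2\int f'^2\cdot\int_{\mathbb R}\Big(\frac{t^2}{4\sinh^2(t/2)}+\frac{t^2}{4\cosh^2(t/2)}\Big)dt=2\pi^2\int f'^2\le\frac{2\pi^2}{\Lambda+1}.
\end{equation}

For $z$ in the square and $x$ in the support of $\nu_K$, define
\[
D_z(x)=\prod_{i<k}\big(1-zh(x_i,x_k)\big)^\beta\prod_i\big(1-z\chi'(x_i)\big).
\]
Pairs of frozen points contribute the factor $1$, and the product over frozen $k$ is a symmetric limit. Since $|zh|\le Ct_*/r$ is small, $D_z$ is analytic in $z$.

For real $t$, the measure $D_t\nu_K$ is the image of $Y\sim\nu_K$ under the inverse of the increasing map $x\mapsto x-t\chi(x)$. This image coincides with $Y+t$ in $[-L,L]$, and each point is moved by at most $t_*$.

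Let $M=t_*+\log^5N$, $M'=M+\log^5N$ and $r_1=\lfloor r/(C_1t_*M')\rfloor$, with a large $C_1$. Let $\mathcal G$ be the set of $M'$-regular sequences with $|x_j-j|\le M$ for $|j|\ge r_1$. Define
\[
G(z)=\nu_K\big(\bar\Phi D_z\mathbf 1_{\mathcal G}\big).
\]
By (\ref{rig}), $\mathcal G$ holds w.o.p. under $D_t\nu_K$. Hence $G(t)-g_K(t)$ is negligible.

To bound $|D_z|$, we use
\[
|1-(t+i\tau)h|\le(1-th)\exp\Big\{\frac{\tau^2h^2}{2(1-th)^2}\Big\},
\]
and the same inequality with $\chi'$ in place of $h$. It gives
\[
|D_{t+i\tau}|\le D_t\exp\Big\{\frac{\tau^2}2\Big(1+\frac{Ct_*}r\Big)Q\Big\},\qquad Q=\beta\sum_{i<k}h^2(x_i,x_k)+\sum_i\chi'(x_i)^2 .
\]
On $\mathcal G$, (\ref{h}) implies
\[
Q-\frac\beta2\iint h^2\lesssim\frac1r+\sum_{i,k}\frac1{\langle i\rangle(\langle i\rangle+\langle k\rangle)^2}\lesssim\frac1r .
\]
Since $r$ exceeds a high power of $\log N$ and $\Lambda\le\log N$, (\ref{en}) yields $(1+Ct_*/r)Q\le\beta\pi^2/\Lambda$. Thus
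\begin{equation}\label{absD}
\nu_K\big(|D_{t+i\tau}|\mathbf 1_{\mathcal G}\big)\le\exp\{\beta\pi^2\tau^2/2\Lambda\}.
\end{equation}

It remains to gain the factor $(L/r)^\theta$. Let $x\in\mathcal G$ and $|i|<r_1$, so that $|x_i|\le r/2$. Then $\partial_ah(x_i,x_k)$ vanishes for $|x_k|\le r$, and is $O(x_k^{-2})$ otherwise. Hence $|\partial_i\log D_z|\le Ct_*/r$. By the choice of $r_1$, if $x,x'\in\mathcal G$ agree for $|j|\ge r'$, where $r'\le r_1$, then
\[
|\log D_z(x)-\log D_z(x')|\le r'/r_1 .
\]
Condition on $(x_j)_{|j|\ge r_1}$ with $|x_j-j|\le M$, and put $y=x^{(r_1)}$. Lemma \ref{l:3} applies to $\nu_{r_1}^y$ and $\Psi=\mathbf 1_{\mathcal G}D_z/D_z(y)$. Moreover, $|\Psi|\ge e^{-1}$ on $\mathcal G$, and $\nu^y_{r_1}(\mathcal G)\ge1/2$. Therefore
\[
\nu_{r_1}^y\big(\bar\Phi D_z\mathbf 1_{\mathcal G}\big)\lesssim(L/r_1)^\theta|D_z(y)|\lesssim(L/r)^\theta\,\nu_{r_1}^y\big(|D_z|\mathbf 1_{\mathcal G}\big).
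\]
Averaging over the conditioning and using (\ref{absD}) completes the proof. $\square$

\end{document}
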